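# An Additive-Noise Approach to Self-Diffusion in Two-Dimensional Fluctuating Hydrodynamics: The Alder–Wainwright Tail

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a Brownian tracer carried by the two-dimensional Navier–Stokes equation with thermal noise and a molecular cut-off, in equilibrium. The viscosity, the diffusivity and the temperature $\theta$ are arbitrary positive constants. We prove that the velocity autocorrelation of the tracer is asymptotic to
$$\frac{\sqrt{17}-1}{8}\sqrt{\frac{\theta}{\pi}}\;\frac{1}{t\sqrt{\log t}},$$
pointwise in time and uniformly over large volumes. For this model, this confirms the long-time tail predicted by Wainwright, Alder and Gass and by Kawasaki in 1971. We also obtain the pointwise tail of the stress autocorrelation, the mean-square displacement of the tracer and a central limit theorem. The proof represents the tracer by a passive scalar with additive noise, which is exact for these questions.

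## 1 Introduction

This paper determines how fast a particle suspended in a two-dimensional fluid forgets its velocity. The fluid $U$ and the particle $Y$ evolve on $\mathbb T_L^2=(\mathbb R/2\pi L\mathbb Z)^2$ according to
$$
\begin{cases}
\partial_tU=\nu_0\Delta U-\Pi(U\cdot\nabla U)+\sqrt{2\nu_0\theta}\,(-\Delta)^{1/2}\Pi\xi,\\
dY_t=U(t,Y_t)\,dt+\sqrt{2\kappa_0}\,dB_t .
\end{cases}\tag{1.1}
$$
Here $\nu_0,\kappa_0,\theta>0$ are the *viscosity*, the *bare diffusivity* and the *temperature*, $\xi$ is a vector-valued space-time white noise, and $B$ is an independent Brownian motion. The operator $\Pi$ projects onto divergence-free fields with wave numbers $0<|k|\le1$.

The first line is the *Landau–Lifshitz–Navier–Stokes equation*. It is a finite system of SDEs whose nonlinearity preserves energy and Lebesgue measure. It is therefore globally well-posed and preserves the centred Gaussian law with covariance $\theta\Pi$. We start $U$ from this law and $Y$ from an independent uniform point, so that $(U,Y)$ is stationary. Our objects are the velocity and stress autocorrelations
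$$
C_L(t)=\mathbb E\big[U(0,Y_0)\cdot U(t,Y_t)\big],\qquad
C_L^{\rm str}(t)=\frac{\mathbb E[\mathcal S(0)\mathcal S(t)]}{\theta\,|\mathbb T_L^2|},\quad \mathcal S=\int U_1U_2\,dx .
$$

Alder and Wainwright [AW70] discovered in simulations that velocity correlations in a fluid decay algebraically. Mode-coupling theory [EHL70] explains this by the formulas
$$
C(t)\approx\frac{\theta}{4\pi(\nu+\kappa)t},\qquad C^{\rm str}(t)\approx\frac{\theta}{32\pi\nu t},\tag{1.2}
$$
where $\nu,\kappa$ are the macroscopic transport coefficients. By the Green–Kubo relations, these coefficients are themselves the time integrals of $C^{\rm str}$ and $C/2$. So in two dimensions they cannot be finite. Solving (1.2) self-consistently gives the decay $(t\sqrt{\log t})^{-1}$ predicted in [WAG71, Kaw71]. The renormalisation-group calculation of Forster, Nelson and Stephen [FNS77] supports this prediction.

A proof faces two difficulties. First, (1.1) is scaling-critical and has no small parameter. Second, the existing methods estimate time integrals of correlations. The interval $[t,2t]$ carries only a fraction of order $1/\log t$ of $\int_0^tC_L$, and $C_L$ is not known to be monotone. Even sharp asymptotics for the integral would therefore not give the tail.

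We represent the tracer by a passive scalar, whose equation has the form of the *additive-noise approximation* of Martini and Mayorcas [MM24]. The density $\varrho$ of a cloud of tracers formally solves a Dean–Kawasaki equation [Dea96], with noise proportional to $\nabla\cdot(\sqrt\varrho\,\xi')$. They propose to freeze $\sqrt\varrho$ at its mean-field value, which here is constant. The normalised density fluctuation then solves
$$
\partial_t\phi+U\cdot\nabla\phi=\kappa_0\Delta\phi+\sqrt{2\kappa_0}\,\nabla\cdot\xi' .\tag{1.3}
$$
The generator of $(U,\phi)$ acts on a Gaussian space, where the tracer is one more species of Fourier mode and can be estimated together with the fluid. On observables linear in $\phi$ the noise coefficient plays no role, so the approximation is exact (Lemma 2.1). Passive scalars were also treated, non-rigorously, in [FNS77].

### 1.1 Main Results

Let
$$
\rho=\frac{\sqrt{17}-1}{2},\quad\text{so that}\quad\rho(1+\rho)=4,\qquad\text{and let}\qquad c_*=\frac\rho4\sqrt{\frac\theta\pi}.
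$$

**Sketch of Theorem 4.3 (Long-time tails).** *There is an absolute constant $c>0$ such that, for all $t\ge t_0(\nu_0,\kappa_0,\theta)$ and all $L\ge t$,*
$$
\Big|t\sqrt{\log t}\;C_L(t)-c_*\Big|+\Big|t\sqrt{\log t}\;C_L^{\rm str}(t)-\frac18\sqrt{\frac\theta\pi}\Big|\le(\log t)^{-c}.
$$

*Sketch of Proof.* A weighted resolvent bound produces correctors that involve only high frequencies. Products of these correctors show that the damping rates of the modes obey an approximate mode-coupling equation, which we solve. Extending the resolvent bound along the imaginary axis gives smoothing estimates, and these yield pointwise information. See Theorem 4.3 for the complete argument.

The limits do not depend on $\nu_0$ or $\kappa_0$. We know of no earlier proof of a pointwise long-time tail for an interacting model in its critical dimension.

For two-dimensional lattice gases, the viscosity was shown to diverge in [LRY05]. The stationary fluid equation was studied at weak coupling in [CK24, KRYZ25]. At fixed coupling, [CET23] bounds the diffusivity of the anisotropic KPZ equation up to $\log\log$ factors. Superdiffusive limit theorems are known for the stochastic Burgers equation and related systems [CMT25, CKM26, Mou26]. These works concern time-integrated quantities or scaling limits.

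**Sketch of Theorem 4.4 (CLT).** *As $t\to\infty$ with $L\ge t$, one has $\mathbb E|Y_t-Y_0|^2\sim4c_*\,t\sqrt{\log t}$. The finite-dimensional distributions of the correspondingly rescaled tracer converge to those of a Brownian motion.*

*Proof.* See Theorem 4.4.

For a frozen Gaussian velocity field, $\sqrt{\log t}$ superdiffusivity was conjectured in [TV12] and proved with increasing precision in [CHT22, CMOW25, ABK24]. Gaussian fields with linear dynamics were treated in [FW24]. In (1.1) the viscosity of the environment diverges at the same rate as the diffusivity of the tracer, and $\rho$ is the limiting ratio of diffusivity to viscosity.

**Remark 1.1 (Methods).** Correctors obtained by truncating the degree, and weights in the degree, go back to [LY97]; see also [GP20, CGT24]. The splitting $A=A^\sharp+A^\flat$ and the diagonal approximation by a running coefficient are adapted from [CMT25]. Conjugation by exponential weights is due to Combes and Thomas [CT73], and the overlap argument in Theorem 3.4 is of Doeblin type. We add a weight depending on the lowest frequency present, the derivation of the mode-coupling equation, and the passage to pointwise estimates.

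**Remark 1.2 (Scope).** The results concern the model (1.1), not Hamiltonian hard discs. The proof uses $\kappa_0>0$.

### 1.2 Discussion of Relative Scalings

Given $t$, define $N$ and $\tau$ by $t=N^2\tau$ and $\tau=(\log N)^{-1/2}$. Set
$$
u(s,x)=N\tau\,U(ts,Nx),\qquad X_s=N^{-1}Y_{ts}.\tag{1.4}
$$
Then $(u,X)$ solves (1.1) on $\mathbb T_R^2$, where $R=L/N$, with cut-off $|k|\le N$. The parameters $(\nu_0,\kappa_0,\theta)$ become
$$
\nu=\nu_0\tau,\qquad\kappa=\kappa_0\tau,\qquad\varepsilon=\theta\tau^2 .
$$
This is a small-noise problem with intensity $\varepsilon$ and correlation length $\delta=1/N$.

In [MM24], higher Wiener chaoses are negligible under conditions such as $\varepsilon\log\delta^{-1}\to0$. Here $\varepsilon\log\delta^{-1}=\theta$, but a similar condition holds on bands of wave numbers of logarithmic width about $n$, a power of $\log\varepsilon^{-1}$. Such a band is narrow enough to be perturbative, yet wide enough to decouple the scales on either side of it.

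| Wave numbers | $\varepsilon\times$ logarithmic width | Treatment |
|---|---|---|
| $1$ to $Q^2$ | $O(\varepsilon n)$ | perturbative (Sec. 4) |
| $Q^2$ to $N'$ | order one | mode-coupling equation (Sec. 3) |
| $N'$ to $N$ | $\sqrt\varepsilon$ | a priori bounds only (Sec. 2) |

*Table 1: The three ranges of scales. The parameters $Q$ and $N'$ are defined in (1.5).*

**Structure of the Paper:** Section 2 proves resolvent bounds for the additive-noise generator. Section 3 constructs correctors and computes the damping rates. Section 4 proves the main theorems. Appendix A evaluates the lattice sums used throughout.

### 1.3 Notations and Conventions

We work in the variables (1.4), with $L\ge t$ and $\varepsilon$ sufficiently small. In particular $R\ge\varepsilon^{-1}$. We fix
$$
\begin{gathered}
\ell=\log\varepsilon^{-1},\quad n=\lceil\ell^{80}\rceil,\quad\beta=n^{-7/8},\quad Q=e^n,\quad\eta=e^{-\ell^2},\\
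\nu_1=n^{3/4}\sqrt\varepsilon,\quad N'=Ne^{-1/\sqrt\varepsilon},\quad\bar\nu=\sqrt{\theta/(8\pi)}.
\end{gathered}\tag{1.5}
$$
Powers of $n$ grow more slowly than any power of $\varepsilon^{-1}$. The number $\eta$ is smaller than any power of $\varepsilon$, and $Q^{-1}\le e^{-\beta n}\le e^{-\ell^{10}}$.

Implicit constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $\nu_0,\kappa_0,\theta$. Terms $o(\cdot)$ refer to $\varepsilon\to0$ and are uniform in everything else.

We write $\langle k\rangle=1\vee|k|$, $k^\perp=(-k_2,k_1)$ and $p\times q=p^\perp\cdot q$.

## 2 Analysis of the Additive-Noise Generator

In this section we write the generator in terms of Wiener chaoses and split its nonlinear part. We then prove the resolvent bound on which the rest of the paper relies (Proposition 2.4).

### 2.1 Exactness of the Approximation

A *mode* $k$ is a wave vector in $R^{-1}\mathbb Z^2\setminus\{0\}$ together with a species, *fluid* or *scalar*. Fluid modes satisfy $|k|\le N$, while scalar modes are unrestricted. Put $(\nu_k,\rho_k)=(\nu,1)$ for fluid modes and $(\nu_k,\rho_k)=(\kappa,\rho)$ for scalar modes.

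If $p,q$ are not both scalar, then $p+q$ has the summed wave vector and is scalar exactly when one of $p,q$ is. Sums over $p+q=k$ run over ordered pairs of modes.

Expand $u$ and the solution of the rescaled equation (1.3) as
$$
u=\sqrt\varepsilon\sum_{k\text{ fluid}}w_k\frac{ik^\perp}{|k|}\frac{e^{ik\cdot x}}{2\pi R},\qquad
\phi=\sum_{k\text{ scalar}}w_k\frac{e^{ik\cdot x}}{2\pi R}.
$$
With $a_k=\partial/\partial w_k$, the generator acts on polynomials by
$$
\mathcal L=\sum_k\Big(\nu_k|k|^2(a_{-k}-w_k)+V_k\Big)a_k,\qquad V_k=\sum_{p+q=k}b(p,q)w_pw_q .
$$
The coefficient $b$ is symmetric, vanishes unless $p+q$ is a mode, and otherwise equals
$$
b(p,q)=\frac{\sqrt\varepsilon}{4\pi R}\cdot
\begin{cases}
\dfrac{(p\times q)(|q|^2-|p|^2)}{|p||q||p+q|},&p,q\text{ fluid},\\[2mm]
\dfrac{p\times q}{|p|},&p\text{ fluid},\ q\text{ scalar}.
\end{cases}\tag{2.1}
$$

We equip polynomials with the $L^2$ norm of the Gaussian law with $w_{-k}=\overline{w_k}$ and $\mathbb E[w_k\overline{w_l}]=\delta_{kl}$. Then $a_k^*=w_k-a_{-k}$ and $[a_k,a_l^*]=\delta_{kl}$.

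The normalised vectors $a_{k_1}^*\cdots a_{k_j}^*1$ form an orthonormal basis. We call them *configurations* of *degree* $\mathcal N=j$. A *sector* is the span of the configurations with a given total wave vector and a given number, zero or one, of scalar modes. A sector is finite-dimensional in each degree. All estimates below take place in one sector and are uniform over sectors.

**Lemma 2.1.** *One has $|b(p,q)|\lesssim\sqrt\varepsilon R^{-1}|p+q|$ and*
$$
\mathcal L=-S_0+A-A^*,\qquad S_0=\sum_k\nu_k|k|^2a_k^*a_k,\qquad A=\sum_{p,q}b(p,q)\,a_p^*a_q^*a_{p+q}.
$$
*The substitution $w_k\mapsto e^{-ik\cdot X}$ for scalar $k$ embeds each sector isometrically into $L^2$ of the stationary law of $(u,X)$. It carries $\mathcal L$ to the generator of $(u,X)$.*

*Proof.* The bound follows from $|p\times q|\le|p+q|(|p|\wedge|q|)$ and $\big||q|^2-|p|^2\big|\le2|p+q|(|p|\vee|q|)$.

Insert $w_p=a_p^*+a_{-p}$ into $\sum_kV_ka_k$. For fluid modes, $b$ is even and $b(p,q)+b(q,l)+b(l,p)=0$ whenever $p+q+l=0$. Hence the terms with three annihilation operators cancel, and those with two give the fluid part of $-A^*$.

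For $p$ fluid and $q$ scalar, $b$ changes sign under $q\mapsto-p-q$ and under $(p,q)\mapsto(-p,p+q)$. The first symmetry removes the terms with two scalar annihilation operators. The second identifies the remaining terms containing $a_{-p}$ with the scalar part of $-A^*$.

The substitution is isometric because the functions $e^{-ik\cdot X}$ are orthonormal and independent of $u$. It sends $\mathcal Lw_k$ to $(\kappa\Delta+u\cdot\nabla)e^{-ik\cdot x}$ evaluated at $X$. Second derivatives in the scalar variables vanish on a sector, so the generators agree. ∎

We write $e^{s\mathcal L}$ for the Markov semigroup of $(u,X)$. It is a contraction on $L^2$, and by Itô's formula polynomials lie in the domain of its generator.

### 2.2 Splitting the Nonlinearity

For $r\in[1,\infty]$ define the running viscosity
$$
D(r)=\Big(\nu_1^2+\frac{\varepsilon}{8\pi}\log_+\frac Nr\Big)^{1/2},\qquad D_k=D(\langle k\rangle).
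$$
The function $r^2D(r)$ is increasing, and
$$
\nu_1\le D(r)\le D(1)=\bar\nu+O(\nu_1),\qquad D(Q^5r)=D(r)-o(\nu_1),\qquad D(N')\asymp\varepsilon^{1/4}.\tag{2.2}
$$
We use the diagonal operators and the norm
$$
S=1+\sum_k\rho_k|k|^2a_k^*a_k,\quad D=D(\sqrt S),\quad G=SD,\quad\Gamma=1+\nu_1S,\quad\|F\|_*=\|G^{-1/2}F\|.
$$
Since $\nu\asymp\kappa\asymp\sqrt\varepsilon$,
$$
\sqrt\varepsilon\,S\lesssim1+S_0\lesssim\Gamma\lesssim G\lesssim S,\qquad\Gamma\lesssim n^{3/4}(1+S_0).\tag{2.3}
$$

The operator $A$ is a sum of *transitions*. Each replaces one mode $k$ of a configuration with $S=\mathsf s$ by a pair with $p+q=k$. Call the transition *sharp* if $|p|,|q|>\sqrt{\mathsf s}$, and *flat* otherwise. This gives $A=A^\sharp+A^\flat$. For each transition put
$$
\Lambda=\sqrt{\mathsf s}\,/\min(|k|,|p|,|q|)\ge1.
$$
A *modification* of $A^\sharp$ or $A^\flat$ multiplies each amplitude by a factor of modulus at most $\Lambda^{1/8}$ that depends on the initial and final configurations.

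**Lemma 2.2.** *For $\omega\in\mathbb R$, the operator $\Sigma_\omega=A^{\sharp*}(G+i\omega)^{-1}A^\sharp$ is diagonal, and*
$$
0\le G-\Sigma_0\lesssim\Gamma,\qquad|\Sigma_\omega-\Sigma_0|\lesssim(\Gamma|\omega|)^{1/2},\qquad A^{\sharp*}S^{-1}A^\sharp\le\tfrac12SD^2 .
$$
*Every modification satisfies $\|G^{-1/2}\tilde A^\sharp G^{-1/2}\mathbf 1_{\mathcal N=j}\|\lesssim j^{1/16}$.*

*Proof.* After a sharp transition, $p$ and $q$ are distinct and are the two longest modes present. The final configuration therefore determines the initial one, as well as $k$ and $\{p,q\}$. It follows that $A^{\sharp*}f(S)A^\sharp$ is diagonal for every function $f$. On the configuration $(k_1,\dots,k_j)$ it equals
$$
\sum_{i=1}^j\ \sum_{p+q=k_i,\ |p|,|q|>\sqrt{\mathsf s}}2b(p,q)^2f(\mathsf s'),
$$
where $\mathsf s'$ is the final value of $S$.

By (A.2), $\Sigma_0=(S-1)(D-\nu_1+o(\nu_1))$, which gives the first bound. The third follows from (A.3).

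For the second bound, use $|G^{-1}-(G+i\omega)^{-1}|\le|\omega|^{1/2}G^{-3/2}$ and
$$
\varepsilon\,\mathsf s\,R^{-2}\sum_{|p|>\sqrt{\mathsf s}}(\nu_1|p|^2)^{-3/2}\lesssim\varepsilon\nu_1^{-3/2}\mathsf s^{1/2}\le(\nu_1\mathsf s)^{1/2}.
$$

For a modification, the same orthogonality bounds the squared norm by a constant times the supremum of $\mathsf s^{-1}\sum_i|k_i|^2(\mathsf s/|k_i|^2)^{1/8}$. By Hölder's inequality this is at most $j^{1/8}$. ∎

**Lemma 2.3.** *Every modification of $A^\flat$, including $A^\flat$ itself, satisfies*
$$
\|S^{-1/2}\tilde A^\flat S^{-1/2}\mathbf 1_{\mathcal N=j}\|\lesssim\sqrt\varepsilon\,j^{3/4}.
$$

*Proof.* Identify vectors $f$ and $h$ of degrees $j$ and $j+1$ isometrically with symmetric $\ell^2$ kernels. By symmetry we may assume $|q|\le|p|$, so that $|q|\le\sqrt{\mathsf s}$. With $k=p+q$ and $\mathbf r$ the remaining modes,
$$
|\langle h,\tilde A^\flat f\rangle|\lesssim\frac{j^{3/2}\sqrt\varepsilon}{R}\sum_{p,q,\mathbf r}|k|\Lambda^{1/8}|h(p,q,\mathbf r)||f(k,\mathbf r)|.
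$$
We have $\Lambda^{1/4}\le\mathsf s^{1/4}|k|^{-1/4}|q|^{-1/4}$ and $\mathsf s\le4\mathsf s'$. Apply the Cauchy–Schwarz inequality with the weight $|q|^{3/2}\mathsf s^{1/4}$. By symmetry of the kernels and Hölder's inequality, the two resulting sums satisfy
$$
\sum|q|^{3/2}\mathsf s^{1/4}|h|^2\lesssim j^{-3/4}\|S^{1/2}h\|^2,
$$
$$
\sum_{k,\mathbf r}|k|^{7/4}|f|^2\,R^{-2}\!\!\sum_{0<|q|\le\sqrt{\mathsf s}}\!\!|q|^{-7/4}\lesssim\sum_{k,\mathbf r}|k|^{7/4}\mathsf s^{1/8}|f|^2\le j^{-7/8}\|S^{1/2}f\|^2 .
$$
The total power of $j$ is $\frac32-\frac38-\frac7{16}=\frac{11}{16}\le\frac34$. ∎

### 2.3 Resolvent Bounds

Let $\mathcal H$ be the part of a sector with $2\le\mathcal N\le n$, and let $P$ be the projection onto it. On $\mathcal H$ define
$$
\mathcal K=P(1-\mathcal L)P+G\,\mathbf 1_{\mathcal N=n}.
$$
Its symmetric part is at least $1+S_0$, so $\mathcal K+i\omega$ is invertible for every real $\omega$.

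Let $\underline k$ be the length of the shortest mode of a configuration. For $K\ge0$ set
$$
W_K=\exp\big(\beta\mathcal N+\beta\log_+(K/\underline k)\big).
$$

**Proposition 2.4.** *Let $\omega\in\mathbb R$ and $H=|G+i\omega|$. For $W=1$ or $W=W_K$, and all $F\in\mathcal H$,*
$$
\|WH^{1/2}(\mathcal K+i\omega)^{-1}F\|\le n\,\|WH^{-1/2}F\|.\tag{2.4}
$$
*Moreover, $\|\mathcal Kg\|_*\lesssim\|G^{1/2}g\|$ for $g\in\mathcal H$. If $F$ has degree two, then $\operatorname{Re}\langle F,\mathcal K^{-1}F\rangle\ge\|F\|_*^2/n$.*

*Proof.* *Factorisation.* Put $\hat G=G+i\omega$ and $T=\hat G^{-1/2}PA^\sharp P\hat G^{-1/2}$. Let $T'$ be the transpose of $T$ in the basis of configurations.

Lemma 2.2 and $H\ge G$ give $\|T\|\le1$ and $\|D^{1/2}TD^{-1/2}\|^2\le\frac12$. Hence $\|T^j\|^2\le\min(1,2^{-j}D(1)/\nu_1)$. Summing the Neumann series,
$$
\|(1-T)^{-1}\|+\|(1+T')^{-1}\|\lesssim\ell.\tag{2.5}
$$
Multiplying out gives
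$$
\mathsf M:=\hat G^{-1/2}(\mathcal K+i\omega)\hat G^{-1/2}=(1+T')(1-T)+\hat G^{-1/2}E\,\hat G^{-1/2},
$$
where
$$
E=1+S_0-\mathbf 1_{\mathcal N<n}(G-\Sigma_\omega)-P(A^\flat-A^{\flat*})P .
$$
The diagonal part of $E$ is $O((\Gamma H)^{1/2})$, by Lemma 2.2 and (2.3). For the flat part, Lemma 2.3 gives $\|S^{-1/2}PA^\flat PS^{-1/2}\|\lesssim\nu_1$, and $H\ge\nu_1S$. Thus
$$
\|H^{-1/2}Eg\|\lesssim\|\Gamma^{1/2}g\|.\tag{2.6}
$$
In particular $\|\mathsf M\|\lesssim1$, which proves the second assertion.

*The case $W=1$.* Let $(\mathcal K+i\omega)g=F$, and put $y=\hat G^{1/2}g$ and $f=\hat G^{-1/2}F$. By (2.3),
$$
\|\Gamma^{1/2}g\|^2\lesssim n^{3/4}\operatorname{Re}\langle g,F\rangle\le n^{3/4}\|y\|\|f\|.\tag{2.7}
$$
By (2.5) and (2.6), $\|y\|\lesssim\ell^2(\|f\|+\|\Gamma^{1/2}g\|)$. Together these give
$$
\|\mathsf M^{-1}\|\lesssim\ell^4n^{3/4}\le n^{4/5}.
$$

*The case $W=W_K$.* A transition inside $\mathcal H$ leaves at least one mode untouched, because $\mathcal N\ge2$. So $\underline k\le\sqrt{\mathsf s}$ both before and after it. If the two values of $\underline k$ differ, the smaller one is $|k|$, $|p|$ or $|q|$.

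Hence $\log W$ changes by at most $\beta(1+\log\Lambda)$. Conjugation by $W^{\pm1}$ therefore multiplies each amplitude by $1+O(\beta\Lambda^{1/8})$. The bounds on modifications give
$$
\|W\mathsf MW^{-1}-\mathsf M\|\lesssim\beta n^{1/16}=n^{-13/16}.
$$
Since $\frac{13}{16}>\frac45$, a Neumann series proves (2.4).

*The lower bound.* Let $\omega=0$, so that $T'=T^*$. If $F$ has degree two, then $T^*f=0$. Therefore
$$
(1-T)y=f-(1+T^*)^{-1}G^{-1/2}Eg.
$$
Pair this with $f$ and use (2.5)–(2.7). With $x=\operatorname{Re}\langle F,g\rangle$ we obtain $\|f\|^2\le x+C\ell n^{3/8}\|f\|\sqrt x$. This implies $x\ge\|f\|^2/n$. ∎

## 3 Effective Theory for Fixed Coupling

In this section we attach a corrector and a damping rate to every mode. We show that the rates obey a closed equation up to small errors (Proposition 3.3) and then solve that equation (Theorem 3.4).

### 3.1 Correctors

**Lemma 3.1.** *Let $K\ge Q^2$, and let $F$ have degree two and involve only modes longer than $K$. Put*
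$$
g=\mathbf 1_{\{\mathcal N\le n-3,\ \underline k>K/Q\}}\,\mathcal K^{-1}F,\qquad r=F+P\mathcal Lg .
$$
*Then $\|G^{1/2}g\|\le n\|F\|_*$ and*
$$
\|G^{1/2}(g-\mathcal K^{-1}F)\|+\|r\|_*+KQ^{-2}\|g\|\lesssim\eta\|F\|_* .
$$

*Proof.* The first bound follows from (2.4). On the discarded configurations $W_K\ge e^{\beta(n-2)}$, whereas $W_KF=e^{2\beta}F$. So (2.4) gives
$$
\|G^{1/2}(g-\mathcal K^{-1}F)\|\le ne^{-\beta(n-4)}\|F\|_*.
$$
On the support of $g$ we have $G\ge\nu_1K^2/Q^2$, which bounds $\|g\|$. Finally, $r=g+\mathcal K(\mathcal K^{-1}F-g)$, and the second assertion of Proposition 2.4 applies. ∎

Write $V_k=V_k^<+V_k^>$, where $V_k^>$ collects the pairs with $|p|,|q|>Q^2\langle k\rangle$. By (A.2), (2.2) and the bound on $b$,
$$
\|V_k^>\|_*^2=\rho_k|k|^2\big(D_k+O(\nu_1)\big),\qquad D_k\|V_k^<\|_*^2\lesssim\|S^{-1/2}V_k^<\|^2\lesssim\varepsilon n|k|^2 .\tag{3.1}
$$
The last inequality uses $1+|p|^2+|q|^2\gtrsim\langle k\rangle^2+|p|^2$. It is the relative scaling of Subsection 1.2.

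Let $g_k$ and $r_k$ be given by Lemma 3.1 with $F=V_k^>$ and $K=Q^2\langle k\rangle$. The only configuration of degree one in this sector is $w_k$, and $Aw_k=V_k$. Therefore
$$
\mathcal L(w_k+g_k)=-m_kw_k+V_k^<+r_k,\qquad m_k:=\nu_k|k|^2+\langle V_k,g_k\rangle,\tag{3.2}
$$
with
$$
\|r_k\|_*+\langle k\rangle\|g_k\|\lesssim\eta|k|.\tag{3.3}
$$
The *damping rate* $m_k$ is real, because all matrices involved are real.

For modes $p,q$ that are not both scalar, put
$$
\gamma_{pq}=a_q^*g_p+a_p^*g_q,\qquad Z_{pq}=a_p^*a_q^*1+\gamma_{pq}.
$$
The commutation relations give
$$
[\mathcal L,a_q^*]=-\nu_q|q|^2a_q^*+\sum_{l+l'=q}b(l,l')a_l^*a_{l'}^*-2\sum_lb(q,l)a_{q+l}^*a_l .\tag{3.4}
$$
Together with (3.2), this yields
$$
\mathcal LZ_{pq}=-(m_p+m_q)\,a_p^*a_q^*1-2b(p,q)w_{p+q}+\Omega_{pq}+E_{pq},\tag{3.5}
$$
where
$$
\Omega_{pq}=a_q^*V_p^<+a_p^*V_q^<,\qquad E_{pq}=a_q^*r_p+a_p^*r_q+[\mathcal L,a_q^*]g_p+[\mathcal L,a_p^*]g_q .
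$$
The polynomials $Z_{pq}$, $\Omega_{pq}$ and $E_{pq}$ involve only degrees from $2$ to $n-1$.

**Lemma 3.2.** *Let the coefficients $c_{pq}$ be supported on pairs in a single sector with $\frac12\le|p|/|q|\le2$. Then, for $\alpha\in\{0,1\}$,*
$$
\begin{aligned}
\Big\|S^{-1/2}\sum c_{pq}\Omega_{pq}\Big\|^2&\lesssim n^2\varepsilon\sum|c_{pq}|^2|p|^2,\\
\Big\|S^{-1/2}\sum c_{pq}E_{pq}\Big\|^2&\lesssim n^2\eta^2\sum|c_{pq}|^2|p|^2,\\
\Big\|S^{-\alpha/2}\sum c_{pq}\gamma_{pq}\Big\|^2&\lesssim n\eta^2\sum|c_{pq}|^2\langle p\rangle^{-2\alpha}.
\end{aligned}
$$

*Proof.* Within a sector, each of $p,q$ determines the other. One of them is fluid, so both have length at most $2N$. Also $S\ge\langle p\rangle^2$ on the support of $g_p$. By (3.1) and (3.3), it thus suffices to prove
$$
\Big\|S^{-\alpha/2}\sum_qa_q^*x_q\Big\|^2\lesssim n\sum_q\|S^{-\alpha/2}x_q\|^2,\qquad
\Big\|S^{-1/2}\sum_q[\mathcal L,a_q^*]x_q\Big\|^2\lesssim n^2\sum_q\langle q\rangle^2\|x_q\|^2
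$$
for polynomials $x_q$ of degree at most $n$, indexed by $|q|\le2N$.

Test against $y$ of degree at most $n+2$. The first bound follows from $\sum_q\|S^{\alpha/2}a_qy\|^2\le(n+2)\|S^{\alpha/2}y\|^2$.

For the second, we treat the three terms of (3.4) by the Cauchy–Schwarz inequality. The first term is controlled by $\sum_q|q|^2\|a_qy\|^2\le\|S^{1/2}y\|^2$. Up to constants, the squares of the other two contributions are at most
$$
\sum_{l,l'}\langle l\rangle^2\|a_la_{l'}y\|^2\cdot\sum_q|q|^2\|x_q\|^2\sum_{|l|\le3N}\frac{\varepsilon}{R^2\langle l\rangle^2}
$$
and
$$
\sum_{q,l}\frac{\varepsilon|q+l|^2}{R^2\langle q\rangle^2}\|a_{q+l}y\|^2\cdot\sum_{q,l}\langle q\rangle^2\|a_lx_q\|^2 .
$$
Since $\varepsilon R^{-2}\sum_{|l|\le3N}\langle l\rangle^{-2}\lesssim1$, both are $\lesssim n^2\|S^{1/2}y\|^2\sum_q\langle q\rangle^2\|x_q\|^2$. ∎

### 3.2 The Mode-Coupling Equation

For $|k|\le N'$ define
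$$
d_k=\frac{m_k}{\rho_k|k|^2D_k},\qquad\mathcal P_k=\big\{(p,q):\ p+q=k,\ \ Q^2\langle k\rangle<|p|,|q|\le N'\big\}.
$$

**Proposition 3.3.** *For $|k|\le N'$ one has $\frac1{2n}\le d_k\le2n$ and*
$$
m_k=\sum_{(p,q)\in\mathcal P_k}\frac{2b(p,q)^2}{m_p+m_q}+O(\varepsilon^{1/9}|k|^2).\tag{3.6}
$$

*Proof.* Lemma 3.1 and (3.1) give
$$
m_k=\langle V_k^>,\mathcal K^{-1}V_k^>\rangle+O(n^2\sqrt\varepsilon\,|k|^2).
$$
By Proposition 2.4, the main term lies between $n^{-1}\|V_k^>\|_*^2$ and $n\|V_k^>\|_*^2$. Since $D_k\gtrsim\varepsilon^{1/4}$, the bounds on $d_k$ follow from (3.1).

Now put $c_{pq}=b(p,q)/(m_p+m_q)$ on $\mathcal P_k$, and let $h=\sum c_{pq}Z_{pq}$. The lower bound on $d$ and (A.1) with $\sigma=2$ give
$$
\sum c_{pq}^2|p|^2\lesssim n^2\ell|k|^2.
$$
By (3.5),
$$
\mathcal Kh-V_k^>=\Big(\sum_{\mathcal P_k}b(p,q)w_pw_q-V_k^>\Big)+h-\sum c_{pq}(\Omega_{pq}+E_{pq}).
$$
By (A.2), the bracket has squared norm $\|\cdot\|_*^2\lesssim D(N')|k|^2\lesssim\varepsilon^{1/4}|k|^2$. For the other terms we use Lemma 3.2, the bound $G\ge\sqrt\varepsilon S$, and $|p|>Q^2$. Their squared norm is $O(n^4\ell\sqrt\varepsilon\,|k|^2)$.

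Therefore (2.4) and Lemma 3.1 give $\|G^{1/2}(h-g_k)\|\lesssim n\varepsilon^{1/8}|k|$. Since $\|V_k\|_*\lesssim|k|$ and $\nu_k\lesssim\sqrt\varepsilon$, we obtain
$$
m_k=\langle V_k,h\rangle+O(\varepsilon^{1/9}|k|^2).
$$
Only the degree-two part of $h$ contributes to $\langle V_k,h\rangle$, and it gives the sum in (3.6). ∎

### 3.3 Universal Damping Rates

The right-hand side of (3.6) is homogeneous of degree $-1$ in $m$. Iterating upper and lower bounds therefore does not improve their ratio. We gain instead by comparing one iteration with two.

**Theorem 3.4.** *There is an absolute constant $c>0$ such that, for every mode with $|k|\le Q^2$,*
$$
m_k=\rho_k\bar\nu|k|^2\big(1+O(\varepsilon^c)\big).
$$

*Proof.* *Reduction to linear inequalities.* We work on the finite set of modes with $|k|\le N'$. Let
$$
a=\tfrac1{400},\qquad v(k)=D_k^{-a},\qquad\delta_k=\varepsilon^{1/9}/D_k.
$$
With $\mu_k$ as in Appendix A, set
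$$
\pi_k(p,q)=\frac{\mu_k(p,q)}{D_k\,D(|p|\wedge|q|)},\qquad[f]_{pq}=\frac{\rho_pf(p)+\rho_qf(q)}{\rho_p+\rho_q},\qquad\mathcal Mf(k)=\sum_{\mathcal P_k}\pi_k(p,q)[f]_{pq}.
$$
On $\mathcal P_k$ we have $|p|/|q|=1+O(Q^{-2})$ and $v(p),v(q)\ge v(k)$. Thus (3.6) and (A.1) give
$$
d_k=\sum_{\mathcal P_k}\frac{\pi_k}{[d]}+O(\delta_k),\qquad\sum_{\mathcal P_k}\pi_k=1+O(\delta_k),\tag{3.7}
$$
$$
\sum_{\mathcal P_k}\pi_k(p,q)\,\big(v(p)\vee v(q)\big)\le\Big(\frac1{1-a}+o(1)\Big)v(k)\le(1+2a)v(k).\tag{3.8}
$$

By convexity, (3.7) implies $d_k\le\mathcal M(1/d)(k)+O(\delta_k)$. In the other direction, use $(\sum\pi_k)^2\le(\sum\pi_k/[d])\,\mathcal Md(k)$ and the a priori bounds on $d$. This gives $1/d_k\le\mathcal Md(k)+O(n^2\delta_k)$.

Put $x=(d-1)_+$ and $y=(1/d-1)_+$. At each mode one of them vanishes, so $z:=x+y=x\vee y\le2n$. Since $1\wedge\delta_k\le\delta_k^a$, we obtain
$$
x\le\mathcal My+\zeta v,\qquad y\le\mathcal Mx+\zeta v,\qquad\zeta:=Cn^2\varepsilon^{a/9}.\tag{3.9}
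$$
Moreover, $z(k)\le\zeta v(k)$ whenever $\delta_k\ge1$.

*An overlap bound.* Let $k$ be a fluid mode with $\delta_k<1$. The kernel $\mathcal M(k,l)=\pi_k(l,k-l)$ charges only fluid modes. We claim that
$$
\sum_l\mathcal M(k,l)\wedge\mathcal M^2(k,l)\ge\tfrac1{30}.\tag{3.10}
$$
Consider the modes $l$ with $D_l\le D_k/4$ and $|l|\le N'/2$. By (A.1), their total $\mathcal M(k,\cdot)$-mass is $\frac14+o(1)$. By (A.4),
$$
\mathcal M(k,l)\le(2+o(1))\,e_l,\qquad e_l:=\frac{\varepsilon}{32\pi^2R^2|l|^2D_kD_l}.
$$
If $D_p\ge D_k/2$, then $|l|\ge Q^5\langle p\rangle$ by (2.2), so $(l,p-l)\in\mathcal P_p$. Keep only these intermediate modes $p$. Using (A.4), and then (A.1) with $\sigma=2$ and $\chi=\chi_l$, we get
$$
\mathcal M^2(k,l)\ge e_l\sum_p\mu_k(p,k-p)\frac{\chi_l(p)+o(1)}{D_p^2}=e_l\big(\overline{\chi_k\chi_l}\,\log2+o(1)\big).
$$
The angular mean equals $\overline{\chi_k\chi_l}=1+\frac12\cos(4\angle(k,l))\ge\frac12$. Hence $\mathcal M^2(k,l)\ge e_l/3\ge\mathcal M(k,l)/7$, and (3.10) follows.

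*Fluid modes.* Let $Z$ be the maximum of $z/v$ over fluid modes, attained at $k$. If $\delta_k\ge1$, then $Z\le\zeta$.

Otherwise, add the inequalities $x\le\mathcal My+\zeta v$ and $x\le\mathcal M^2x+3\zeta v$, and do the same with $x$ and $y$ exchanged. Since $z=x+y=x\vee y$,
$$
2z(k)\le\sum_l\big(\mathcal M(k,l)\vee\mathcal M^2(k,l)\big)z(l)+4\zeta v(k).
$$
By (3.8) and (3.10),
$$
2Z\le\Big((1+2a)+(1+2a)^2-\tfrac1{30}\Big)Z+4\zeta\le\Big(2-\tfrac1{60}\Big)Z+4\zeta .
$$
In both cases $Z\lesssim\zeta$.

*Scalar modes.* Let $Z'$ be the maximum of $z/v$ over scalar modes. For scalar $k$, every pair in $\mathcal P_k$ contains one mode of each species. So (3.8) and (3.9) give
$$
Z'\le(1+2a)\frac{\rho Z'+Z}{1+\rho}+\zeta .
$$
Since $\rho/(1+\rho)<\frac23$, we get $Z'\lesssim\zeta$.

Finally, $D_k=\bar\nu+O(\nu_1)$ for $|k|\le Q^2$, which completes the proof. ∎

## 4 Pointwise Theory for Long Times

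In this section we turn resolvent bounds into estimates at fixed times (Lemma 4.1). We then deduce the long-time tails (Theorem 4.3) and the central limit theorem (Theorem 4.4).

### 4.1 Smoothing Estimates

**Lemma 4.1.** *The following hold in every sector.*

1. *Let $\psi$ be a $C^1$ path of polynomials of bounded degree, and put $F=\mathcal L\psi-\partial_s\psi$. For $0\le s_0\le s_1$,*
$$
\|e^{(s_1-s_0)\mathcal L}\psi(s_0)-\psi(s_1)\|^2\lesssim e^{2s_1}\varepsilon^{-1/2}\int_{s_0}^{s_1}\|S^{-1/2}F(s)\|^2ds .
$$
2. *If $F$ has degree at most $n$ and $s\in[\frac14,1]$, then*
$$
\|e^{s\mathcal L}F\|+\|e^{s\mathcal L}\mathcal LF\|\le\varepsilon^{-C}\|S^{-1/2}F\|.
$$
3. *If $F$ has degree three and total wave vector zero, and $s\in[\frac14,1]$, then*
$$
\|e^{s\mathcal L}F\|\lesssim n^3\|F\|_*.
$$

*Proof.* *Reduction to finite dimensions.* Let $\mathcal L_M$ be the compression of $\mathcal L$ to degrees at most $M$, where $M$ is large. Lemmas 2.2 and 2.3 give
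$$
\|S^{-1/2}AS^{-1/2}\mathbf 1_{\mathcal N=j}\|\lesssim j^{3/4}.\tag{4.1}
$$
Let $\mathsf N=\mathcal N+\varepsilon^{-3}$ and $0\le\alpha\le4$. By (4.1), conjugation by $\mathsf N^\alpha$ changes $S^{-1/2}(A-A^*)S^{-1/2}$ by $O(\varepsilon^{3/4})$ in norm. So (2.3) gives
$$
\operatorname{Re}\langle\mathsf N^\alpha y,\mathsf N^\alpha(1-\mathcal L_M)y\rangle\gtrsim\sqrt\varepsilon\,\|S^{1/2}\mathsf N^\alpha y\|^2 .\tag{4.2}
$$
In particular $\|\mathsf N^3e^{s\mathcal L_M}F\|\le e^s\|\mathsf N^3F\|$.

Let $M\to\infty$ with everything else fixed. In degrees at most $M+1$ we have $S=O(M^2)$, so
$$
\|A\mathbf 1_{\mathcal N=M}e^{s\mathcal L_M}F\|=O(M^{-1/4}).
$$
Duhamel's formula and contractivity now give $e^{s\mathcal L_M}F\to e^{s\mathcal L}F$. It therefore suffices to prove the three claims for $\mathcal L_M$.

*Claim 1.* The difference $y(s)=e^{(s-s_0)\mathcal L_M}\psi(s_0)-\psi(s)$ solves $\partial_sy=\mathcal L_My+F$ with $y(s_0)=0$. Apply (4.2) with $\alpha=0$, followed by the inequalities of Young and Gronwall.

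*Claim 2.* Let $\mathcal R=(1+i\omega-\mathcal L_M)^{-1}$ and $|F|_\alpha=\|S^{-1/2}\mathsf N^\alpha F\|$. By (4.2),
$$
\|S^{1/2}\mathsf N^\alpha\mathcal RF\|\lesssim\varepsilon^{-1/2}|F|_\alpha.
$$
The identity $i\omega\mathcal RF=F-(1-\mathcal L_M)\mathcal RF$ and (4.1) then give $\langle\omega\rangle|\mathcal RF|_\alpha\lesssim\varepsilon^{-1/2}|F|_{\alpha+1}$. Hence, for $F$ of degree at most $n+1$ and $1\le j\le4$,
$$
\|\mathcal R^jF\|\le\varepsilon^{-C}\langle\omega\rangle^{1-j}\|S^{-1/2}F\|.\tag{4.3}
$$
For $j\ge2$, Fourier inversion gives
$$
\frac{s^{j-1}e^{-s}}{(j-1)!}\,e^{s\mathcal L_M}=\frac1{2\pi}\int_{\mathbb R}e^{i\omega s}\,\mathcal R^j\,d\omega .\tag{4.4}
$$
Take $j=4$, and use (4.3) together with $\mathcal R^4\mathcal L_M=(1+i\omega)\mathcal R^4-\mathcal R^3$.

*Claim 3.* This sector has no configuration of degree one. Put $\mathcal R_n=(\mathcal K+i\omega)^{-1}$ and $\mathcal B=(G+A)\mathbf 1_{\mathcal N=n}$. On $\mathcal H$ we then have $\mathcal R=\mathcal R_n+\mathcal R\mathcal B\mathcal R_n$, and so
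$$
\mathcal R^3F=\mathcal R_n^3F+\sum_{j=1}^3\mathcal R^{4-j}\mathcal B\,\mathcal R_n^jF .
$$
Iterate (2.4) with $W=W_0=e^{\beta\mathcal N}$, using $H\ge G$ and $H\gtrsim\langle\omega\rangle$. This gives
$$
\|e^{\beta\mathcal N}H^{1/2}\mathcal R_n^jF\|\lesssim n^j\langle\omega\rangle^{1-j}\|F\|_* .
$$
By (4.1), it follows that $\|S^{-1/2}\mathcal B\mathcal R_n^jF\|\le\eta\langle\omega\rangle^{1-j}\|F\|_*$. Combining these bounds with (4.3),
$$
\|\mathcal R^3F\|\lesssim n^3\langle\omega\rangle^{-2}\|F\|_*.
$$
Now apply (4.4) with $j=3$. ∎

### 4.2 Long-Time Tails

Both the velocity of the tracer and the stress are sums over pairs of opposite wave vectors. Fix a species. For a fluid mode $p$, let $p'$ be the mode of that species with wave vector $-p$. Given a function $\varphi$ with $|\varphi|\le1$, put $\lambda=(1+\rho_{p'})\bar\nu$ and
$$
J=\frac1R\sum_{p\text{ fluid}}\varphi(p)\,a_p^*a_{p'}^*1,\qquad J_*=\frac1R\sum_{p\text{ fluid}}\varphi(p)e^{-\lambda|p|^2/2}\,a_p^*a_{p'}^*1 .
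$$
Note that $\|J_*\|\lesssim1$, although $\|J\|$ can be of order $N$.

**Proposition 4.2.** *For an absolute constant $c>0$,*
$$
\|e^{\mathcal L/2}J-J_*\|\lesssim\varepsilon^c,\qquad\langle J,e^{\mathcal L}J\rangle=\|J_*\|^2+O(\varepsilon^c).
$$

*Proof.* Split $J=J^<+J^>$ according to whether $|p|\le Q^2$.

*High frequencies.* We have $\|J^>\|_*^2\lesssim\nu_1^{-1}\log N\lesssim\varepsilon^{-2}$. The sector has no configuration of degree one. So Lemma 3.1 with $K=Q^2$ gives
$$
J^>=r-\mathcal Lg,\qquad\|r\|_*+\|g\|\lesssim\eta/\varepsilon.
$$
Claim 2 of Lemma 4.1 yields $\|e^{\mathcal L/2}J^>\|\le\varepsilon^{-C}\eta$.

*Low frequencies.* For $|p|\le Q^2$, Theorem 3.4 gives $\lambda_p:=m_p+m_{p'}=\lambda|p|^2(1+O(\varepsilon^c))$. Set
$$
c_p(s)=R^{-1}\varphi(p)e^{-\lambda_ps},\qquad\psi(s)=\sum_{|p|\le Q^2}c_p(s)Z_{pp'} .
$$
The last bound of Lemma 3.2 gives
$$
\|S^{-1/2}(\psi(0)-J^<)\|\lesssim n\eta,\qquad\|\psi(\tfrac12)-J_*\|\lesssim\varepsilon^c.
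$$
By Claim 2, the first error contributes at most $\varepsilon^{-C}\eta$ at time $\frac12$. It remains to compare $e^{\mathcal L/2}\psi(0)$ with $\psi(\frac12)$.

Since $b(p,p')=0$, identity (3.5) gives $\mathcal L\psi-\partial_s\psi=F_1+F_2$, where
$$
F_1=\sum c_p\,\Omega_{pp'},\qquad F_2=\sum c_p\,(E_{pp'}+\lambda_p\gamma_{pp'}).
$$
For $s\le1$ we have $\sum|c_p(s)|^2|p|^2\lesssim\Theta(s)^2$, where $\Theta(s)=Q^4\wedge s^{-1}$.

The polynomial $F_1$ has degree three, and its modes have length at most $2Q^4$. So $D\asymp1$ on its support. Lemma 3.2 therefore gives
$$
\|F_1(s)\|_*\lesssim n\sqrt\varepsilon\,\Theta(s),\qquad\|S^{-1/2}F_2(s)\|\lesssim n\eta\,\Theta(s).
$$
By Duhamel's formula,
$$
e^{\mathcal L/2}\psi(0)-\psi(\tfrac12)=\int_0^{1/4}e^{(1/2-s)\mathcal L}(F_1+F_2)(s)\,ds+\Big(e^{\mathcal L/4}\psi(\tfrac14)-\psi(\tfrac12)\Big).
$$
In the integral, apply Claim 3 to $F_1$ and Claim 2 to $F_2$. Since $\int_0^1\Theta\lesssim n$, the integral is $O(n^5\sqrt\varepsilon)$. By Claim 1, the bracket is $O(n\varepsilon^{1/4})$. This proves the first assertion.

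*The correlation.* We have $\mathcal L_M^*=(-1)^{\mathcal N}\mathcal L_M(-1)^{\mathcal N}$, and $J$ and $J_*$ have degree two. Letting $M\to\infty$,
$$
\langle J,e^{\mathcal L}J\rangle=\big\langle(-1)^{\mathcal N}e^{\mathcal L/2}J,\ e^{\mathcal L/2}J\big\rangle=\|J_*\|^2+O(\varepsilon^c).\qquad∎
$$

**Theorem 4.3.** *There is an absolute constant $c>0$ with the following property. For all $\nu_0,\kappa_0,\theta>0$ there exists $t_0$ such that, for all $t\ge t_0$ and $L\ge t$, the stationary solution of (1.1) satisfies*
$$
\Big|t\sqrt{\log t}\;C_L(t)-\frac{\sqrt{17}-1}{8}\sqrt{\frac\theta\pi}\Big|+\Big|t\sqrt{\log t}\;C_L^{\rm str}(t)-\frac18\sqrt{\frac\theta\pi}\Big|\le(\log t)^{-c}.
$$

*Proof.* By Lemma 2.1, $u_j(X)=\frac{\sqrt\varepsilon}{2\pi}J$, where $p'$ is scalar and $\varphi(p)=ip_j^\perp/|p|$. Apply Proposition 4.2 and sum over $j=1,2$. Replacing the Riemann sum by an integral costs $O(1/R)$, so
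$$
\mathbb E[u(0,X_0)\cdot u(1,X_1)]=\frac{\varepsilon}{4\pi^2}\Big(\int_{\mathbb R^2}e^{-(1+\rho)\bar\nu|p|^2}dp+O(\varepsilon^c)\Big)=\frac{\varepsilon\,(1+O(\varepsilon^c))}{4\pi(1+\rho)\bar\nu}.
$$

For the stress, take $p'$ fluid and $\varphi(p)=-p_1p_2/|p|^2$. Lattice symmetry gives $\sum_p\varphi(p)=0$, so
$$
\frac1{2\pi R}\int u_1u_2\,dx=\frac{\varepsilon}{2\pi}J.
$$
The angular mean of $\varphi^2$ is $\frac18$, and each configuration occurs twice in $J_*$. Hence $\|J_*\|^2=\pi/(8\bar\nu)+O(1/R)$.

Undoing the scaling (1.4), we obtain
$$
C_L(t)=\frac{\theta\tau\,(1+O(\varepsilon^c))}{4\pi(1+\rho)\bar\nu\,t},\qquad C_L^{\rm str}(t)=\frac{\theta\tau\,(1+O(\varepsilon^c))}{32\pi\bar\nu\,t}.
$$
Insert $\tau=\sqrt{2/\log t}\,(1+O(\varepsilon\ell))$, $\bar\nu=\sqrt{\theta/(8\pi)}$ and $1/(1+\rho)=\rho/4$. Since $\varepsilon\asymp1/\log t$, decreasing $c$ absorbs the implicit constants. ∎

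### 4.3 Central Limit Theorem

Displacements of the tracer are lifted to $\mathbb R^2$.

**Theorem 4.4.** *Let $\nu_0,\kappa_0,\theta>0$, and let $t\to\infty$ with $L\ge t$. Then*
$$
\mathbb E|Y_t-Y_0|^2=(4c_*+o(1))\,t\sqrt{\log t}.
$$
*The finite-dimensional distributions of $s\mapsto(2c_*t\sqrt{\log t})^{-1/2}(Y_{ts}-Y_0)$ converge to those of a standard planar Brownian motion.*

*Proof.* Given $(U,B)$, the flow of the tracer equation preserves area. So $Y_s$ is conditionally uniform, and $\mathbb E[U(s,Y_s)\mid U,B]=0$. The drift is thus uncorrelated with $B$, and
$$
\mathbb E|Y_t-Y_0|^2=4\kappa_0t+2\int_0^t(t-s)C_L(s)\,ds .
$$
The first claim follows from Theorem 4.3 and $|C_L|\le C_L(0)\lesssim1$.

Let $k$ be a scalar mode of bounded length, and put $\psi(s)=e^{-m_ks}(w_k+g_k)$. By (3.2),
$$
\mathcal L\psi-\partial_s\psi=e^{-m_ks}(V_k^<+r_k+m_kg_k).
$$
Apply Claim 1 of Lemma 4.1 with (3.1), (3.3) and Theorem 3.4. For each fixed $s$ this gives
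$$
\|e^{s\mathcal L}w_k-e^{-\rho\bar\nu|k|^2s}w_k\|\to0.
$$
By stationarity and the Markov property, for every $s_0\ge0$,
$$
\mathbb E\big[e^{-ik\cdot(X_{s_0+s}-X_{s_0})}\,\big|\,\mathcal F_{s_0}\big]-e^{-\rho\bar\nu|k|^2s}\to0\quad\text{in }L^2,
$$
where $(\mathcal F_s)$ is the filtration of $(u,X)$.

The lattice spacing $1/R$ tends to zero, and the increments of $X$ are bounded in $L^2$ by the first claim. The convergence therefore extends to all $k\in\mathbb R^2$.

Successive conditioning shows that the increments of $X$ converge to independent centred Gaussians, with variance $2\rho\bar\nu$ per coordinate and unit time. Finally, $2\rho\bar\nu N^2\sim2c_*t\sqrt{\log t}$. ∎

## Appendix A: One-Loop Sums

In this appendix we evaluate the lattice sums that determine $D$ and $\rho$. For $p+q=k$ put
$$
\mu_k(p,q)=\frac{2b(p,q)^2}{\rho_k|k|^2\,(\rho_p|p|^2+\rho_q|q|^2)}.
$$
Let $\vartheta$ be the angle between $k$ and $p$. Define $\chi_k(p)=2\sin^22\vartheta$ if $k$ is fluid, and $\chi_k(p)=2\sin^2\vartheta$ if $k$ is scalar. A bar denotes the angular mean, so $\overline{\chi_k}=1$.

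**Lemma A.1.** *Let $k$ be a mode and $\langle k\rangle\le r_1\le r_2\le\infty$. Let $\sum'$ run over the pairs with $p+q=k$ and $r_1<|p|,|q|\le r_2$. For $\sigma\in[0,2]$, and any function $\chi$ of the direction of $p$ with $\|\chi\|_{C^1}\lesssim1$,*
$$
{\sum}'\frac{\mu_k(p,q)\chi(p)}{D(|p|\wedge|q|)^\sigma}=\overline{\chi_k\chi}\int_{D(r_2)}^{D(r_1)}x^{1-\sigma}dx+O\big(\varepsilon D(r_2)^{-\sigma}\big).\tag{A.1}
$$
*If $\mathsf s'=\mathsf s_0+\rho_p|p|^2+\rho_q|q|^2$ with $0\le\mathsf s_0\le r_1^2$, then*
$$
{\sum}'\frac{2b(p,q)^2}{\mathsf s'D(\sqrt{\mathsf s'})}=\rho_k|k|^2\big(D(r_1)-D(r_2)+o(\nu_1)\big),\tag{A.2}
$$
$$
{\sum}'\frac{2b(p,q)^2}{\mathsf s'}\le\tfrac12\rho_k|k|^2D(r_1)^2 .\tag{A.3}
$$

*Proof.* Every term has $|p|\asymp|q|$, $|p|\le2N$ and $\mu_k\lesssim\varepsilon R^{-2}|p|^{-2}$. Each dyadic shell in $|p|$ therefore contributes $O(\varepsilon D(r_2)^{-\sigma})$ to (A.1). So we may restrict to $2r_1<|p|\le(r_2\wedge N)/2$, where the constraints on $q$ hold automatically.

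In this range, (2.1) gives
$$
b(p,q)^2=\frac{\varepsilon|k|^2}{32\pi^2R^2}\big(\chi_k(p)+O(|k|/|p|)\big).
$$
For fluid $k$ there is one assignment of species to $(p,q)$, and $\rho_k(\rho_p+\rho_q)=2$. For scalar $k$ there are two, and $\rho_k(\rho_p+\rho_q)=\rho(1+\rho)=4$. In both cases, for a fixed wave vector $p$,
$$
\sum_{\text{species}}\mu_k(p,q)=\frac{\varepsilon}{32\pi^2R^2|p|^2}\big(\chi_k(p)+O(|k|/|p|)\big).\tag{A.4}
$$

Replace $D(|p|\wedge|q|)$ by $D(|p|)$, and the lattice sum by an integral. On the shell $|p|\asymp r$, these replacements and the error in (A.4) cost $O(\varepsilon D(r_2)^{-\sigma}r_1/r)$, which is summable over the shells. Restoring the boundary shells, we arrive at
$$
\overline{\chi_k\chi}\;\frac{\varepsilon}{16\pi}\int_{r_1\wedge N}^{r_2\wedge N}D(r)^{-\sigma}\frac{dr}r .
$$
Since $D\,dD=-\frac{\varepsilon}{16\pi}\frac{dr}r$ for $r<N$, this proves (A.1).

Taking $\sigma=0$ and using $\varepsilon=o(\nu_1^2)$ gives (A.3).

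For (A.2), write $\tilde D=D(|p|\wedge|q|)$. Since $\mathsf s'\asymp|p|^2$, the summand equals
$$
\rho_k|k|^2\,\frac{\mu_k(p,q)}{\tilde D}\Big(1+O(r_1^2/|p|^2)+O(\varepsilon/\tilde D^2)\Big).
$$
The main term is given by (A.1) with $\sigma=1$. After division by $\rho_k|k|^2$, the first error sums to $O(\varepsilon/\nu_1)$. The second sums to $O(\varepsilon\ell/\nu_1)$, by (A.1) with $\sigma=2$. Both are $o(\nu_1)$. ∎
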